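# Complete holomorphic vector fields and automorphisms of $(\mathbb C^*)^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Andersén classified the complete vector fields on $(\mathbb C^*)^n$ with Laurent polynomial coefficients and showed that they preserve the Haar form. In dimension two we remove the polynomial hypothesis and find normal forms for all complete holomorphic vector fields. A new, purely transcendental family appears. The main step is a proof of the conjecture that every holomorphic automorphism of $(\mathbb C^*)^2$ preserves the Haar form up to sign. In particular, $(\mathbb C^*)^2$ does not have the density property. The proof rests on a non-squeezing theorem for Runge balls, obtained from special Lagrangian tori.

## 1. Introduction

### Previous results

Andersén [A1, A2] determined all systems $\dot z_i=z_ip_i(z)$, with Laurent polynomials $p_i$, that are *complete* on $(\mathbb C^*)^n$, meaning that all solutions exist for all complex time. For $n=2$ they are, after a monomial change of variables,
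$$\dot z_1=az_1,\qquad \dot z_2=z_2\,p(z_1). \tag{1}$$
He deduced that complete algebraic fields preserve the Haar form $\bigwedge dz_i/z_i$. His proof applies Borel's theorem to finite sums of monomials, and he observes in [A2] that the classification fails for transcendental coefficients.

Later classifications, such as those of Brunella [Br] and Kaliman–Kutzschebauch–Leuenberger [KKL], also concern algebraic fields. Bustinduy [Bu] treats holomorphic fields on $\mathbb C^2$ whose foliation is algebraic.

The following results on transcendental automorphisms of $(\mathbb C^*)^2$ are recorded in [A2, §1].

* Suzuki linearized the holomorphic $\mathbb C^*$-actions.
* Nishimura determined the automorphisms that extend to $\mathbb C^2$ and preserve $dz_1\wedge dz_2$.
* Peschl claimed that all automorphisms extending to $\mathbb C^2$ preserve the Haar form, but his proof was incomplete.

The conjecture that all automorphisms preserve the Haar form up to sign appears in [A2, §1] for $n=2$, and in Forstnerič–Kutzschebauch [FK, §2.1] for all $n\ge2$. The latter survey also records the well-known problem of whether $(\mathbb C^*)^n$ has the *density property*. This property means that the complete holomorphic fields generate a dense Lie subalgebra of all holomorphic fields. To my knowledge, neither question had been settled for any $n\ge 2$.

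### New results

Put $e(t)=e^{2\pi it}$. Through $z_j=e(x_j)$ we identify $(\mathbb C^*)^2$ with
$$X=\mathbb C^2/\mathbb Z^2 .$$
Write $\partial_j=\partial/\partial x_j$, $\sigma=dx_1\wedge dx_2$ and $T=\mathbb R^2/\mathbb Z^2$. Then $\sigma$ is a constant multiple of the Haar form, $H_2(X,\mathbb Z)=\mathbb Z[T]$, and $\int_T\sigma=1$.

Let $\tau\in\mathbb R\setminus\mathbb Q$, and let $g$ be a $1$-periodic entire function with $\int_0^1g=0$. Let $X_{\tau,g}$ be the quotient of $\mathbb C^2$ by the commuting maps
$$(u,v)\mapsto(u+1,v),\qquad (u,v)\mapsto(u+\tau,\ v+1+g(u)).$$
The action is free because $\tau$ is irrational. It is proper because $\sum_{k=0}^{n-1}g(u+k\tau)=o(n)$ uniformly on horizontal strips of finite width, as the Fourier series of $g$ shows.

**Theorem 1.** *A holomorphic vector field on $X$ is complete if and only if a biholomorphism carries it to one of the following:*

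* **(I)** *a constant field $a_1\partial_1+a_2\partial_2$ on $X$;*
* **(II)** *a field $b(x_1)\partial_2$ on $X$, with $b$ entire and $1$-periodic;*
* **(III)** *a field $c\,\partial_v$, with $c\in\mathbb C^*$, on some $X_{\tau,g}$ for which*
$$h(u+\tau)-h(u)=g(u) \tag{2}$$
*has no $1$-periodic entire solution $h$.*

*In case (III), $\limsup_{q\to\infty}q^{-1}\log\big(1/\operatorname{dist}(q\tau,\mathbb Z)\big)=\infty$. There exist complete fields on $X$ that are not conjugate to any field of type (I) or (II).*

Every field (1), even with $p$ an arbitrary holomorphic function, is of type (II) if $a=0$. If $a\neq0$, a shear $x_2\mapsto x_2-h(x_1)$ conjugates it to type (I). So the fields in the last assertion are new even up to conjugacy.

**Theorem 2.** *Every holomorphic automorphism $F$ of $X$ satisfies $F^*\sigma=\pm\sigma$. Every complete holomorphic vector field on $X$ preserves $\sigma$, and $X$ does not have the density property.*

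Let $B_R\subset\mathbb C^2$ be the open ball of radius $R$ about $0$. We also write $\sigma$ for the standard holomorphic $2$-form on $\mathbb C^2$. A *Runge embedding* is an injective holomorphic map $F:B_R\to X$ such that $\{g\circ F:g\in\mathcal O(X)\}$ is dense in $\mathcal O(B_R)$.

**Theorem 3.**

**(a)** *If $F:B_R\to X$ is a Runge embedding with $F^*\sigma=\sigma$, then $\pi R^2\le1$.*

**(b)** *There is an absolute constant $C_0$ such that $|\det dF(0)|\le C_0$ for every Runge embedding $F:B_1\to X$.*

*In particular, no Runge domain in $(\mathbb C^*)^2$ is biholomorphic to $\mathbb C^2$.*

All three theorems concern dimension two. The conjecture for $n\ge3$ is not settled here.

### Method and credits

The Runge property lets us extend the Euclidean Kähler form of a ball to a Kähler form on $X$ that is flat at infinity. For every such form we find a special Lagrangian torus through the centre of the ball on which $\operatorname{Re}\sigma$ has total mass $1$. The part of this torus inside the ball has mass at least $\pi R^2$.

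This follows the scheme of Gromov's non-squeezing theorem [G]. Viewing special Lagrangian surfaces as complex curves goes back to Harvey–Lawson [HL]. The deformation step follows McLean [M] and Hofer–Lizan–Sikorav [HLS]. Collins–Jacob–Lin [CJL] combine these tools to construct torus fibrations on Ricci-flat surfaces. The link between convexity and Kähler forms is in the spirit of Duval–Sibony [DS]. The new flows are built by the Anosov–Katok method [AK], in the Baire category form of Fathi–Herman [FH].

## 2. Special Lagrangian tori

Write $x_j=\theta_j+i\rho_j$ and $\rho=(\rho_1,\rho_2)$. On both $X$ and $\mathbb C^2$ put
$$\omega_{\rm E}=d\theta_1\wedge d\rho_1+d\theta_2\wedge d\rho_2=i\partial\bar\partial|\rho|^2 .$$

**Proposition 4.** *Let $\omega$ be a Kähler form on $X$ that equals $C\omega_{\rm E}$ outside a compact set, where $C>0$ is a constant. Through every $p\in X$ there is a smoothly embedded oriented torus $L$ with*
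$$\omega|_L=0,\qquad \operatorname{Im}\sigma|_L=0,\qquad \operatorname{Re}\sigma|_L>0,\qquad \int_L\operatorname{Re}\sigma=1 .$$

Some condition at infinity is needed for results of this kind: Yuan [Y] constructs an exact Kähler form on $X$ with no special Lagrangian fibration.

We use three standard facts. See [G], [W, Chapter 2] and [MS, §§2.3, 2.6 and Appendix E].

* **Gromov compactness.** Let $J_k\to J$ be a $C^\infty$-convergent sequence of compatible almost complex structures on a closed symplectic manifold. A sequence of $J_k$-holomorphic tori of bounded area has a subsequence converging to a $J$-holomorphic map from a connected nodal curve of arithmetic genus one. The areas converge, and the images converge in the Hausdorff metric.
* **Adjunction.** Consider a closed connected $J$-holomorphic curve of genus $g$ and class $A$ in an almost complex $4$-manifold. If it is nonconstant and not multiply covered, then $A\cdot A-c_1(A)+2-2g\ge0$, with equality exactly when it is embedded.
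* **Similarity principle.** A complex function solving $q_{\bar\zeta}=\alpha q+\beta\bar q$, with $\alpha,\beta$ smooth, is locally the product of a holomorphic function and a continuous function without zeros.

### Proof of Proposition 4

**Step 1: almost complex structures.** Let $J_0$ be the constant complex structure with holomorphic coordinates
$$\xi_1=\theta_1+i\theta_2,\qquad \xi_2=\rho_1-i\rho_2 .$$
Direct computation gives
$$\operatorname{Re}\sigma=\tfrac i2\sum_j d\xi_j\wedge d\bar\xi_j,\qquad \omega_{\rm E}-i\operatorname{Im}\sigma=d\xi_1\wedge d\xi_2 . \tag{3}$$

For $t\in[0,1]$ put $\omega_t=(1-t)C\omega_{\rm E}+t\omega$. These are Kähler forms. We have $\int_T\omega_t=0$, because $\omega_t$ vanishes on a distant torus $\{\rho=\text{const}\}$. Define $f_t>0$ by $\omega_t^2=f_t^2\omega_{\rm E}^2$, and set
$$\Omega_t=f_t^{-1}\omega_t-i\operatorname{Im}\sigma .$$

At each point, $f_t^{-1}\omega_t$ is a positive Hermitian form of determinant one. It therefore equals $A^*\omega_{\rm E}$ for some $A\in SL_2(\mathbb C)$, and $A^*\sigma=\sigma$. Put $J_t=A^{-1}J_0A$ at that point. By (3), the $(0,1)$-vectors of $J_t$ form the kernel of $\Omega_t$. Hence $J_t$ does not depend on the choice of $A$, and it is smooth in $t$ and in the point.

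The following properties follow from (3).

* $J_t$ is compatible with the symplectic form $\operatorname{Re}\sigma$.
* $\Omega_t$ is a nowhere vanishing $(2,0)$-form for $J_t$. In particular $c_1(TX,J_t)=0$.
* A real tangent $2$-plane is $J_t$-complex exactly when $\omega_t$ and $\operatorname{Im}\sigma$ both vanish on it.

Choose $R_0>|\rho(p)|$ such that $\omega=C\omega_{\rm E}$ on $\{|\rho|\ge R_0\}$. On this set $J_t=J_0$ for all $t$.

Let $E$ be the set of $t\in[0,1]$ for which there is an embedded $J_t$-holomorphic torus through $p$ in the class $[T]$. It suffices to show that $1\in E$. The torus $p+T$ shows that $0\in E$. We prove that $E$ is closed and open.

**Step 2: $E$ is closed.** Let $L$ be a $J_t$-holomorphic torus through $p$. The function $\xi_2$ is holomorphic on $L\cap\{|\rho|>R_0\}$, and $|\xi_2|=|\rho|$. If $\max_L|\rho|>R_0$, the maximum principle makes the set of maximum points open and closed in $L$. This contradicts $p\in L$. Thus
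$$L\subset\{|\rho|\le R_0\}.$$

Now let $t_k\in E$ tend to $t$, with corresponding tori $L_k$. Each has symplectic area $\int_{L_k}\operatorname{Re}\sigma=1$. For $M>2R_0$, the region $\{|\rho|\le R_0\}$ embeds in the closed symplectic manifold $(X/iM\mathbb Z^2,\operatorname{Re}\sigma)$. The almost complex structures extend to this manifold by $J_0$. Gromov compactness therefore gives a $J_t$-holomorphic nodal limit in $\{|\rho|\le R_0\}\subset X$. It has total area $1$ and passes through $p$.

Since $H_2(X,\mathbb Z)=\mathbb Z[T]$, the area of each nonconstant component is a positive integer. So there is exactly one nonconstant component. It has class $[T]$ and is not multiply covered. By connectedness, its image is the image of the whole limit, so it contains $p$.

The normalization of this component has genus at most one. The genus is not zero, because $\pi_2(X)=0$. Finally $[T]\cdot[T]=0$ and $c_1=0$, so adjunction shows that the component is an embedded torus. Hence $t\in E$.

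**Step 3: $E$ is open.** Let $t_0\in E$, with torus $L$, and put $f=f_{t_0}|_L$. Let $N\subset TX|_L$ be the Euclidean normal bundle, and fix $0<\alpha<1$. For a small section $\nu\in C^{2,\alpha}(N)$, let $\iota_\nu:L\to X$ be the embedding $x\mapsto x+\nu(x)$. Define
$$\mathcal P(t,\nu)=\big(\iota_\nu^*\operatorname{Im}\sigma,\ \iota_\nu^*\omega_t\big).$$
Both forms are closed on $X$ and have integral zero over $T$. So $\mathcal P$ is a smooth map into the Banach space $\mathcal Y$ of pairs of $C^{1,\alpha}$ two-forms on $L$ with integral zero.

Since $L$ is $J_{t_0}$-complex, the map $\nu\mapsto(i_\nu\Omega_{t_0})|_L$ is a real bundle isomorphism from $N$ onto $\Lambda^{1,0}L$. Every $(1,0)$-form on $L$ can be written uniquely as ${*a}-ia$ with $a$ real, where $*$ is the Hodge star of the Riemann surface $L$. Consequently
$$\nu\longmapsto a=(i_\nu\operatorname{Im}\sigma)|_L$$
identifies $N$ with $T^*L$, and $(i_\nu\omega_{t_0})|_L=f\,{*a}$. By Cartan's formula, the derivative of $\mathcal P$ in $\nu$ at $(t_0,0)$ is
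$$Da=\big(da,\ d(f\,{*a})\big).$$

We use the following standard consequence of elliptic theory. For a smooth positive function $f$ on a closed connected Riemann surface, the operator $\varphi\mapsto d(f\,{*d\varphi})$ maps $C^{3,\alpha}/\mathbb R$ isomorphically onto the $C^{1,\alpha}$ two-forms of integral zero.

*The operator $D$ is onto $\mathcal Y$.* Given $(\beta_1,\beta_2)\in\mathcal Y$, first find $a_1={*d\varphi_1}$ with $da_1=\beta_1$. Then solve $d(f\,{*d\varphi_2})=\beta_2-d(f\,{*a_1})$ and take $a=a_1+d\varphi_2$.

*Its kernel has real dimension two.* The same scalar equation shows that each class in $H^1(L,\mathbb R)$ contains exactly one element of $\ker D$, and that this element is smooth.

*A nonzero element of the kernel has no zeros.* Write $L=\mathbb C/\Lambda$ with coordinate $\zeta$, and $a=q\,d\zeta+\bar q\,d\bar\zeta$. The equation $Da=0$ reads
$$q_{\bar\zeta}=(\bar q)_\zeta,\qquad (fq)_{\bar\zeta}+(f\bar q)_\zeta=0 .$$
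Therefore $2fq_{\bar\zeta}+f_{\bar\zeta}\,q+f_\zeta\,\bar q=0$. If $q\not\equiv0$, the similarity principle shows that its zeros are isolated and have positive index. The indices sum to zero, because $q$ is a section of the trivial line bundle over a closed surface. So $q$ has no zeros.

It follows that evaluation at $p$ is an isomorphism $\ker D\to T_p^*L$. Hence $D$ restricts to an isomorphism from $\{a:a(p)=0\}$ onto $\mathcal Y$.

By the implicit function theorem, for each $t$ near $t_0$ there is a small $\nu_t$ with $\nu_t(p)=0$ and $\mathcal P(t,\nu_t)=0$. The embedded torus $\iota_{\nu_t}(L)$ contains $p$ and has $J_t$-complex tangent planes. It is smooth by elliptic regularity. The form $\operatorname{Re}\sigma$ stays positive on it, so with its complex orientation it has class $[T]$. Thus $t\in E$.

We conclude that $E=[0,1]$. ∎

## 3. Runge balls and automorphisms

**Lemma 5.** *Let $F:B_R\to X$ be a Runge embedding and let $0<r<R$. There is a Kähler form $\omega$ on $X$ such that $F^*\omega=\omega_{\rm E}$ on $B_r$ and $\omega=C\omega_{\rm E}$ outside a compact set, for some $C>0$.*

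*Proof.* Put $U=F(B_R)$ and $K=F(\overline{B_r})$. The domains of holomorphy $U\subset X\cong(\mathbb C^*)^2$ form a Runge pair. So the $\mathcal O(X)$-hull of $K$ equals its $\mathcal O(U)$-hull, which is $K$ [H, Theorem 4.3.3].

Choose an open set $U'$ with $K\subset U'\Subset U$. By [H, Theorem 5.1.6] there is a smooth strictly plurisubharmonic function $\varphi$ on $X$ with $\varphi<0$ on $K$ and $\varphi>0$ on $X\setminus U'$.

Let $\chi_1$ be a smooth, convex, nondecreasing function that vanishes on $(-\infty,\max_K\varphi]$ and has $\chi_1'>0$ on $[0,\infty)$. Then $\chi_1\circ\varphi$ is plurisubharmonic, vanishes on $K$, and is strictly plurisubharmonic at every point outside $U'$. Take $\beta\in C_c^\infty(U)$ equal to $1$ on $U'$, and put
$$u_1=\tfrac12\beta\,|F^{-1}|^2+A\,\chi_1\circ\varphi .$$
For every $A>0$ this function is strictly plurisubharmonic on $U'$ and outside $\operatorname{supp}\beta$. The remaining set $\operatorname{supp}\beta\setminus U'$ is compact, so for large $A$ it is strictly plurisubharmonic everywhere. On $K$ it equals $\frac12|F^{-1}|^2$.

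Next choose $m>\max_K|\rho|^2$. Let $\eta$ be a smooth function equal to $1$ on $(-\infty,m+2]$ and to $0$ on $[m+3,\infty)$. Let $\chi_2$ be smooth, convex and nondecreasing, zero on $(-\infty,m]$, with $\chi_2'=1$ on $[m+1,\infty)$. Put
$$u_2=\eta(|\rho|^2)\,u_1+C\chi_2(|\rho|^2).$$
This is strictly plurisubharmonic outside the compact set $\{m+2\le|\rho|^2\le m+3\}$, and also on that set once $C$ is large. The form $\omega=i\partial\bar\partial u_2$ has the required properties. ∎

### Proof of Theorem 3(a)

Fix $r<R$. Take $\omega$ from Lemma 5, and take the torus $L$ through $F(0)$ from Proposition 4.

The surface $\Sigma=F^{-1}(L)\cap B_r$ is properly embedded in $B_r$ and contains $0$. Both $\omega_{\rm E}$ and $\operatorname{Im}\sigma$ vanish on it. By (3), $\Sigma$ is a complex curve in the coordinates $(\xi_1,\xi_2)$, and $\operatorname{Re}\sigma$ restricts to its Euclidean area form. In these coordinates $B_r$ is still the round ball of radius $r$.

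Lelong's inequality says that a closed complex curve in $B_r$ passing through the centre has area at least $\pi r^2$. Since $\operatorname{Re}\sigma$ is positive on all of $L$, we get
$$\pi r^2\le\int_\Sigma\operatorname{Re}\sigma\le\int_L\operatorname{Re}\sigma=1 .$$
Now let $r\to R$. ∎

### Proof of Theorem 3(b)

We rescale as in the proof of Bloch's theorem, using the following observation.

$(*)$ *Let $F:B_R\to X$ be a Runge embedding. If a holomorphic map $\Psi:B_{R'}\to B_R$ has a holomorphic left inverse $\Phi:B_R\to\mathbb C^2$, then $F\circ\Psi$ is a Runge embedding.*

Indeed, polynomials $P$ are dense in $\mathcal O(B_{R'})$, and $P=(P\circ\Phi)\circ\Psi$ with $P\circ\Phi\in\mathcal O(B_R)$. In particular, $(*)$ applies to injective affine maps $\Psi$.

By considering $F(rs)$ and letting $r\uparrow1$, we may assume that $F$ is holomorphic near $\overline{B_1}$. Write $F^*\sigma=j\sigma$. Let
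$$M=\max_{|s|\le1}(1-|s|)^2|j(s)|\ \ge\ |j(0)|>0$$
be attained at $s^0$, and put $\delta=(1-|s^0|)/2$. On $B_1$ define
$$F_1(s)=F(s^0+\delta s),\qquad k(s)=\frac{j(s^0+\delta s)}{j(s^0)} .$$
We have $M=4\delta^2|j(s^0)|$ and $|s^0+\delta s|\le1-\delta$. Hence $|k|\le4$ and $k(0)=1$.

Consider the map
$$\Phi(s)=\Big(s_1,\ \int_0^{s_2}k(s_1,t)\,dt\Big),\qquad s\in B_1 .$$
It satisfies $|\Phi|\le4$, $\Phi(0)=0$, $d\Phi(0)=I$ and $\Phi^*\sigma=k\sigma$. By the Cauchy estimates there is an absolute constant $\varepsilon\in(0,\frac12)$ such that $\|d\Phi-I\|\le\frac12$ on $\overline{B_{2\varepsilon}}$. The contraction principle then gives a holomorphic map $\Psi:B_\varepsilon\to B_{2\varepsilon}$ with $\Phi\circ\Psi=\mathrm{id}$.

Choose $\lambda$ with $\lambda^2=\delta^2j(s^0)$. Then $F_1^*\sigma=\lambda^2\Phi^*\sigma$ and $|\lambda|^2=M/4$. By $(*)$, the map $s\mapsto F_1(\Psi(s/\lambda))$ is a Runge embedding of $B_{|\lambda|\varepsilon}$. It pulls $\sigma$ back to $\sigma$. Part (a) gives $\pi\varepsilon^2M/4\le1$, so
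$$|j(0)|\le C_0:=\frac4{\pi\varepsilon^2}.$$

Finally, suppose $F:\mathbb C^2\to X$ were a biholomorphism onto a Runge domain. The maps $s\mapsto F(Rs)$ would be Runge embeddings of $B_1$ with Jacobian $R^2\det dF(0)$ at $0$. This is impossible for large $R$. ∎

### Proof of Theorem 2

For $a\in\mathbb C^2$ let $\iota_a:B_1\to X$ be the map $s\mapsto a+s/4 \bmod\mathbb Z^2$. It is injective. On its image, each $z_j$ lies in a sector of opening $\pi$. By Runge's theorem in one variable, the branch $x_j=(2\pi i)^{-1}\log z_j$ is there a locally uniform limit of polynomials in $z_j$. So $\iota_a$ is a Runge embedding.

Let $F$ be an automorphism of $X$, and write $F^*\sigma=j\sigma$. Each $F\circ\iota_a$ is a Runge embedding, so Theorem 3(b) gives
$$|j(a)|\le16\,C_0\qquad\text{for all }a\in\mathbb C^2 .$$
By Liouville's theorem $j$ is constant. Since $F_*[T]=\pm[T]$, we get $j=\int_TF^*\sigma=\pm1$.

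For the flow of a complete field, the sign is $+$ by continuity in time. Complete fields are therefore divergence free with respect to $\sigma$. The divergence free fields form a closed Lie subalgebra that does not contain $e(x_1)\partial_1$. So the density property fails. ∎

## 4. The normal forms

We use the following consequence of Suzuki's classification of proper flows on $\mathbb C^2$ [S]. See also the summary in [Bu, §1].

**Suzuki's theorem.** *Suppose a nonzero complete holomorphic vector field on $\mathbb C^2$ has a nonconstant meromorphic first integral. Then, in suitable global holomorphic coordinates $(u,v)$ on $\mathbb C^2$, it has one of the first integrals*
$$u,\qquad u^mv^n,\qquad u^m\big(u^\ell v+P(u)\big)^n .$$
*Here $m,n$ are nonzero integers, $\ell\ge1$, and $P$ is a polynomial with $P(0)\ne0$.*

The fields (I)–(III) are clearly complete. Conversely, let $V\not\equiv0$ be a complete field on $X$. Let $\widetilde V$ be its lift to $\mathbb C^2$, and let $\Gamma\cong\mathbb Z^2$ be the deck group.

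By Theorem 2 the form $i_V\sigma$ is closed. Hence $i_{\widetilde V}\sigma=dH$ for a nonconstant entire function $H$, and $H$ is a first integral of $\widetilde V$. So Suzuki's theorem applies. The group $\Gamma$ preserves the foliation with isolated singularities that $\widetilde V$ defines.

We shall use several times that

$(**)$ *$\Gamma$ preserves no line $\{u=\mathrm{const}\}$.*

Otherwise the quotient of that line by the free and proper action of $\mathbb Z^2$ would be a compact complex curve in the Stein manifold $X$.

**Step 1: the first integral is $u$.** The foliation defined by $u^mv^n$ has exactly one singular point. That point would be fixed by $\Gamma$, which is impossible.

In the third case put $w=u^\ell v+P(u)$. The foliation is defined by the form
$$\big(mw+n\ell u^\ell v+nuP'(u)\big)\,du+nu^{\ell+1}\,dv,$$
which has no zeros. The line $\{u=0\}$ is a leaf. On its complement, $(u,w)\in\mathbb C^*\times\mathbb C$ are coordinates. The leaves there are $\{w=0\}$ and the components of the curves $u^mw^n=\text{const}\neq0$, and all of these are isomorphic to $\mathbb C^*$. Thus $\{u=0\}$ is the only simply connected leaf. It is then $\Gamma$-invariant, contrary to $(**)$.

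**Step 2: the form of the deck group.** Complete holomorphic fields on $\mathbb C$ are affine, so $\widetilde V=(\alpha(u)v+\beta(u))\partial_v$. Write $\sigma=k(u,v)\,du\wedge dv$, where $k$ has no zeros.

Invariance of $\sigma$ says that $k\cdot(\alpha v+\beta)$ is independent of $v$. If $\alpha(u)\ne0$, this function of $v$ has exactly one zero, which is impossible. So $\alpha\equiv0$. Then $\beta\not\equiv0$, and therefore $k=k(u)$. Replacing $v$ by $k(u)v$, we obtain
$$\sigma=du\wedge dv,\qquad \widetilde V=b(u)\,\partial_v .$$

Each $\gamma\in\Gamma$ preserves $\sigma$ and permutes the lines $\{u=\text{const}\}$. Hence
$$\gamma(u,v)=\big(A_\gamma u+B_\gamma,\ A_\gamma^{-1}v+D_\gamma(u)\big),$$
with constants $A_\gamma,B_\gamma$ and an entire function $D_\gamma$.

Suppose some $A_\gamma\ne1$. Since $\Gamma$ is abelian, the unique fixed point of $u\mapsto A_\gamma u+B_\gamma$ is then fixed by all of $\Gamma$, contrary to $(**)$. So all $A_\gamma=1$. The homomorphism $\gamma\mapsto B_\gamma$ is nonzero, again by $(**)$. Invariance of $\widetilde V$ gives $b(u+B_\gamma)=b(u)$.

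Choose a basis $\gamma_1,\gamma_2$ of $\Gamma$ with $B_{\gamma_1}\ne0$. If the homomorphism is not injective, choose the basis so that also $B_{\gamma_2}=0$. Rescale $u$ so that $B_{\gamma_1}=1$.

The equation $h_1(u+1)-h_1(u)=D_{\gamma_1}(u)$ has an entire solution, because $H^1(\mathbb C/\mathbb Z,\mathcal O)=0$. After replacing $v$ by $v-h_1(u)$ we have
$$\gamma_1(u,v)=(u+1,v),\qquad \gamma_2(u,v)=(u+\tau,\ v+D(u)).$$
Here either $\tau=0$ or $\tau\in\mathbb C\setminus\mathbb Q$. The function $D$ is $1$-periodic because $\gamma_1$ and $\gamma_2$ commute. The form $du\wedge dv$ is a nonzero constant multiple of $\sigma$.

**Step 3: the case $\tau=0$.** The action is free, so $D$ has no zeros. In the coordinates $x_1=u$, $x_2=v/D(u)$, the group $\Gamma$ is the standard $\mathbb Z^2$ and $V=(b/D)(x_1)\,\partial_2$. This is type (II).

**Step 4: the case $\tau\notin\mathbb Q$.** The entire function $b$ has periods $1$ and $\tau$, so it is constant.

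We claim that $D_0=\int_0^1D(u)\,du$ is nonzero. Take a singular square in $\mathbb C^2$ with the following sides. The bottom is $[0,1]\times\{0\}$, and the top is its image under $\gamma_2$. The left side is any path from $(0,0)$ to $\gamma_2(0,0)$, and the right side is its image under $\gamma_1$. This square projects to a generator of $H_2(X,\mathbb Z)$.

The form $v\,du$ is $\gamma_1$-invariant, and $\gamma_2^*(v\,du)-v\,du=D(u)\,du$. By Stokes' theorem, the integral of $du\wedge dv$ over the square is $\pm D_0$. Since $\int_T\sigma\neq0$, the claim follows.

Rescale $v$ so that $D=1+g$ with $g(u)=\sum_{m\ne0}g_m\,e(mu)$. Now $\widetilde V=c\,\partial_v$ with $c\neq0$.

Suppose (2) has a $1$-periodic entire solution $h$. Put $x_2=v-h(u)$ and $x_1=u-\tau x_2$. Then $\Gamma$ becomes the standard $\mathbb Z^2$ and $V=c(\partial_2-\tau\partial_1)$. This is type (I).

The coefficients $g_m$ decay faster than any exponential. So the series
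$$h(u)=\sum_{m\ne0}\frac{g_m}{e(m\tau)-1}\,e(mu)$$
is an entire solution of (2) whenever $|e(m\tau)-1|\ge e^{-K|m|}$ for some $K$ and all $m\neq0$. This bound holds if $\tau\notin\mathbb R$. It also holds if $\tau$ is real and the limsup in Theorem 1 is finite.

If (2) has no solution, then $\tau$ is therefore real, the limsup is infinite, and we are in case (III). This proves all of Theorem 1 except its last assertion.

## 5. Existence of the new flows

Let $\mathcal F$ be the space of holomorphic flows $\phi:\mathbb C\times X\to X$, with the topology of locally uniform convergence. It is closed in the space of continuous maps into the complete flat manifold $X$. So it is completely metrizable.

By Theorem 2, a flow with generator $V$ has a cohomology class $[i_V\sigma]\in H^1(X,\mathbb C)$. This class depends continuously on the flow. Its *period group*, the image of $H_1(X,\mathbb Z)$ in $\mathbb C$, is unchanged by conjugation with any automorphism, again by Theorem 2.

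Let $G$ be the group of automorphisms that act trivially on $H_1(X,\mathbb Z)$. They preserve $[T]$, hence $\sigma$, so conjugation by $G$ preserves the class $[i_V\sigma]$ itself.

For $\tau\in\mathbb R$ put $W_\tau=(-\tau,1)$ and $\ell^\tau_t(x)=x+tW_\tau$. Let $\mathcal A\subset\mathcal F$ be the closure of the set of all $G$-conjugates of the flows $\ell^\tau$. It is a nonempty, $G$-invariant Baire space.

The class of any $\phi\in\mathcal A$ has the form $-[dx_1+\tau(\phi)\,dx_2]$, where $\tau:\mathcal A\to\mathbb R$ is continuous. The conjugates of $\ell^\tau$ with $\tau$ irrational are dense in $\mathcal A$, and so are those with $\tau$ rational. In particular, for each $r\in\mathbb Q$ the set $\{\phi:\tau(\phi)\ne r\}$ is open and dense.

**Claim.** *For every $N$, the open set*
$$O_N=\{\phi\in\mathcal A:\ \|d\phi_t(0)\|>N\text{ for some real }t\}$$
*is dense in $\mathcal A$.*

*Proof.* It suffices to approximate $F\ell^\tau F^{-1}$, where $F\in G$ and $\tau=m/q$ is rational. Put $y(x)=qx_1+mx_2$, so that $y(W_\tau)=0$. For $c\in\mathbb C$, the shear
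$$S_c(x)=x+c\,e(y(x))\,W_\tau$$
belongs to $G$ and has inverse $S_{-c}$.

For real $\tau'\ne\tau$ put $\delta=y(W_{\tau'})=m-q\tau'$. Then
$$S_c\,\ell^{\tau'}_t\,S_c^{-1}(x)=x+tW_{\tau'}+c\,\big(e(t\delta)-1\big)\,e(y(x))\,W_\tau .$$
Fix $\epsilon\in\mathbb C$, take $c=\epsilon/(2\pi i\delta)$, and let $\tau'\to\tau$. The limit flow
$$\psi^\epsilon_t(x)=x+t\,\big(1+\epsilon\,e(y(x))\big)\,W_\tau$$
therefore lies in $\mathcal A$. It tends to $\ell^\tau$ as $\epsilon\to0$.

Let $a=F^{-1}(0)$, and choose an arbitrarily small $\epsilon\ne0$ such that $\epsilon\,e(y(a))$ is real. For real $t$, the point $\psi^\epsilon_t(a)$ stays in the compact torus $a+T$, on which $dF$ and its inverse matrix are bounded. On the other hand,
$$d\psi_t^\epsilon(a)=I+2\pi i\,t\,\epsilon\,e(y(a))\,W_\tau\otimes dy$$
is unbounded in $t$. Hence $F\psi^\epsilon F^{-1}\in O_N$, which proves the claim. ∎

By Baire's theorem there is a flow $\phi\in\bigcap_NO_N$ with $\tau=\tau(\phi)$ irrational. Its period group is $\mathbb Z+\tau\mathbb Z$.

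A field of type (II) has $i_V\sigma=-b(x_1)\,dx_1$, so its period group is cyclic. Thus $\phi$ is not conjugate to such a field.

Suppose $\phi$ were conjugate to the flow of $a_1\partial_1+a_2\partial_2$. Then $a_1\mathbb Z+a_2\mathbb Z=\mathbb Z+\tau\mathbb Z$, so $a_1$ and $a_2$ are real. For real time, that flow consists of translations by elements of the compact group $T$. Hence $\|d\phi_t(0)\|$ would be bounded for real $t$, which contradicts $\phi\in\bigcap_NO_N$.

This completes the proof of Theorem 1. ∎

## 6. Remarks

**The Runge hypothesis in Theorem 3(a) and (b) is necessary.** The following is a holomorphic version of a linear trick of Polterovich. The vectors $(2R,0)$ and $(2iR,1/(2R))$ have determinant $1$, and every nonzero vector in the lattice they generate has length at least $2R$. The element of $SL_2(\mathbb C)$ sending them to the standard basis therefore induces an injective map $B_R\to X$ preserving $\sigma$, for every $R$.

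**Higher dimensions.** Let $0=k_0<\dots<k_r=n$ with $k_j-k_{j-1}\le2$. Suppose $\dot z_i=z_ip_i(z)$ is complete on $(\mathbb C^*)^n$, where the $p_i$ are arbitrary holomorphic functions and $p_i$ depends only on $z_1,\dots,z_{k_j}$ whenever $i\le k_j$. Then the field preserves the Haar form. Indeed, its flow is block triangular, and the diagonal blocks are automorphisms of $\mathbb C^*$ or $(\mathbb C^*)^2$ isotopic to the identity. Each block has logarithmic Jacobian $1$, by Theorem 2 for the blocks of size two.

**What is not decided.** The proof of Proposition 4 is specific to dimension two, so the general case $n\ge3$ remains open. We do not decide whether $(\mathbb C^*)^2$ contains a non-Runge copy of $\mathbb C^2$. We also do not determine exactly which pairs $(\tau,g)$ in case (III) have $X_{\tau,g}\cong X$.

## References

[A1] E. Andersén, *Ordinary differential equations with only entire solutions*, arXiv:math/9706201.

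[A2] E. Andersén, *Complete vector fields on $(\mathbb C^*)^n$*, Proc. Amer. Math. Soc. 128 (2000); arXiv:math/9808090.

[AK] D. Anosov, A. Katok, *New examples in smooth ergodic theory. Ergodic diffeomorphisms*, Trans. Moscow Math. Soc. 23 (1970).

[Br] M. Brunella, *Complete polynomial vector fields on the complex plane*, Topology 43 (2004).

[Bu] A. Bustinduy, *Complete holomorphic vector fields on $\mathbb C^2$ whose underlying foliation is polynomial*, Internat. J. Math. 21 (2010); arXiv:0902.4726.

[CJL] T. Collins, A. Jacob, Y.-S. Lin, *Special Lagrangian submanifolds of log Calabi–Yau manifolds*, Duke Math. J. 170 (2021); arXiv:1904.08363.

[DS] J. Duval, N. Sibony, *Polynomial convexity, rational convexity, and currents*, Duke Math. J. 79 (1995).

[FH] A. Fathi, M. Herman, *Existence de difféomorphismes minimaux*, Astérisque 49 (1977).

[FK] F. Forstnerič, F. Kutzschebauch, *The first thirty years of Andersén–Lempert theory*, Anal. Math. 48 (2022); arXiv:2111.08802.

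[G] M. Gromov, *Pseudo holomorphic curves in symplectic manifolds*, Invent. Math. 82 (1985).

[H] L. Hörmander, *An Introduction to Complex Analysis in Several Variables*, 3rd ed., North-Holland, 1990.

[HL] R. Harvey, H. B. Lawson, *Calibrated geometries*, Acta Math. 148 (1982).

[HLS] H. Hofer, V. Lizan, J.-C. Sikorav, *On genericity for holomorphic curves in four-dimensional almost-complex manifolds*, J. Geom. Anal. 7 (1997).

[KKL] S. Kaliman, F. Kutzschebauch, M. Leuenberger, *Complete algebraic vector fields on affine surfaces*, arXiv:1411.5484.

[M] R. McLean, *Deformations of calibrated submanifolds*, Comm. Anal. Geom. 6 (1998).

[MS] D. McDuff, D. Salamon, *$J$-holomorphic Curves and Symplectic Topology*, 2nd ed., Amer. Math. Soc., 2012.

[S] M. Suzuki, *Sur les opérations holomorphes du groupe additif complexe sur l'espace de deux variables complexes*, Ann. Sci. École Norm. Sup. (4) 10 (1977).

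[W] C. Wendl, *Holomorphic Curves in Low Dimensions*, Lecture Notes in Math. 2216, Springer, 2018.

[Y] H. Yuan, *An exact Kähler form on $(\mathbb C^*)^2$ without a global SYZ fibration*, arXiv:2611.10532.
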